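\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\co}{\colon\thinspace}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
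\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Brauer groups and descent for commutative ring spectra of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

An Azumaya algebra over a commutative ring $R$ can be studied directly, or through its category of modules, which is invertible under the tensor product of $R$-linear categories. The second point of view is the one suited to cohomology. Categories can be glued along very general covers, and so a cocycle always produces an invertible category. To recover an algebra from it, one has to find a compact generator.

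In derived algebraic geometry such generators were constructed by To\"en for fppf covers \cite{toen}, and by Antieau--Gepner for \'etale covers of connective ring spectra \cite{antieau-gepner}. Stefanich proved that no cover is needed if $R$ is connective and truncated: every invertible $R$-linear category is the category of modules over an Azumaya algebra \cite{stefanich}. Much less is known without connectivity. Gepner and Lawson pointed to descent for generators as one of two basic tools that are missing for nonconnective rings, and they developed a substitute for finite Galois extensions \cite{gepner-lawson}. Generators have since been produced for \'etale covers of suitable spectral Deligne--Mumford stacks by Antieau--Meier--Stojanoska \cite{ams}, and for forms of the $K(n)$-local category split by Morava $E$-theory by Mor \cite{mor}.

Our aim is to supply this tool for all the rings of finite chromatic height, away from the prime $2$. Say that an $\EE_\infty$-ring $R$ has {\em bounded height} if, for each prime $p$, it is annihilated by some nonzero finite $p$-local spectrum. Every commutative algebra over $KO$, $TMF$, a Lubin--Tate spectrum, $L_n\Sph$ or $L_n^f\Sph$ has this property. Our main result, Theorem~\ref{thm:main}, is that {\em if $R$ has bounded height and $2$ is a unit in $\pi_0R$, then every invertible $R$-linear presentable $\infty$-category is the category of modules over an Azumaya $R$-algebra.} There is no evenness, regularity or finiteness hypothesis on $R$, and no local triviality hypothesis on the category. It follows that, for these rings, the Brauer space satisfies descent along every map $R \to S$ which is descendable in the sense of Mathew \cite{mathew-galois}.

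The usual way to descend a generator is to refine the cover by a finite one and push forward. This is not possible here. For example, evaluation at a point $\QQ^{S^1} \to \QQ$ is descendable, but it does not map to any nonzero algebra which is perfect over $\QQ^{S^1}$. We will instead enlarge $R$ in a controlled way until a compact object can be written down, and then carry that object back to $R$.

The first ingredient is the representation theory of the symmetric groups. At an odd prime, suitable idempotents approximately separate the even and odd parts of the homology of a perfect module. We use this to show that a product of two maps which vanish in homology becomes {\em null}, and not just nilpotent, after tensoring with a nonzero perfect module. As a result, certain residue fields map to infinite tensor products of endomorphism algebras of perfect modules (Theorem~\ref{thm:matrix}). This allows compact objects to be carried back along the operation of killing an even class by $\EE_\infty$-cells, even though that operation is far from finite.

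The second ingredient is a form of Fredholm theory. Once enough even classes have been killed, the homological algebra of $R$ has dimension one. We can then construct a compact endomorphism $e$ in any invertible category such that $1-e$ is not an equivalence, and the cofiber of $1-e$ is a nonzero compact object.

Several ideas are borrowed. The use of symmetric group idempotents to produce projective homology is due to Jeff Smith \cite{hopkins-smith}, \cite[Appendix C]{ravenel}; for related uses of Schur functors in characteristic zero see \cite{hyslop}. Simplifying an $\EE_\infty$-ring by attaching cells is the method of Mathew \cite{mathew-residue} and of Burklund--Schlank--Yuan \cite{bsy}, whose Nullstellensatz is an essential input. Compact morphisms and the Calkin formalism come from the theory of dualizable categories \cite{efimov,lurie-sag}.\footnote{Burklund--Clausen--Levy have announced that Morava $E$-theory is a $T(n)$-local colimit of finite Galois extensions of the $T(n)$-local sphere; see \cite{ben-moshe}. This is close to the case $R_0 = L_n^f\Sph$ of Theorem~\ref{thm:matrix}. We do not use it.}

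The main theorem is proved in Section~\ref{sec:generators}, and Section~\ref{sec:descent} gives the consequences for descent. Our methods do not treat the prime $2$ or rings of unbounded height.

\section{Graded linear algebra}

In this section we collect the algebra that will be needed. Throughout, $p$ is an odd prime and all symmetries follow the Koszul sign rule.

\subsection{Young symmetrizers}

Let $W = W_0 \oplus W_1$ be a free $\ZZ/2$-graded $\ZZ_{(p)}$-module of rank $(a|b)$. We grade its tensor powers by the number of factors from $W_1$, and call this the {\em level}. The odd abelian subalgebra $\nn = \Hom(W_0,W_1)$ of $\mathfrak{gl}(W)$ raises level by one, and so its exterior algebra $\Lambda\nn$ acts on the tensor powers.

We recall the following facts about the Schur functors $S_\lambda$ in characteristic zero. We write $\lambda'$ for the conjugate of a partition $\lambda$.
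\begin{itemize}
\item \cite{berele-regev} The module $S_\lambda W_\QQ$ is nonzero if and only if $\lambda_{a+1} \leq b$. In this case it is a simple $\mathfrak{gl}(W_\QQ)$-module. Its lowest level is the number of boxes of $\lambda$ below row $a$, and the part in that level generates it over $\Lambda\nn$.
\item The module $W_\QQ \otimes S_\lambda W_\QQ$ is the sum of the $S_\mu W_\QQ$, where $\mu$ is obtained by adding a box to $\lambda$. The Jucys--Murphy element $\Omega = \sum_{k} (0\ k)$ acts on $S_\mu W_\QQ$ by the content $j-i$ of the added box $(i,j)$.
\item \cite[\S2]{kac} Suppose that $\lambda_a \geq b \geq \lambda_{a+1}$. Apply all $ab$ elementary matrices of $\nn$ to the lowest level of $S_\lambda W_\QQ$, followed by all $ab$ elementary matrices of $\Hom(W_1,W_0)$. The result is multiplication by
\begin{equation}
\label{eq:kac}
\pm \prod_{i \leq a,\ j \leq b} (\lambda_i + \lambda'_j - i - j + 1).
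\end{equation}
This is Kac's product over the odd positive roots, written in terms of $\lambda$.
\end{itemize}

\begin{definition}
For $a,b \geq 1$, let $\lambda = \lambda(a,b)$ be the partition with $\lambda_{a+1} \leq b$ such that
\[
\lambda_i = b + (p-1)(a-i) \text{ for } i \leq a, \qquad \lambda'_j = a + (p-1)(b-j) \text{ for } j \leq b.
\]
We write $m$ for its number of boxes.
\end{definition}

The diagram of $\lambda$ is an $a \times b$ rectangle with a staircase attached on the right and another below. The staircases are $p$-cores, since they or their conjugates have $\beta$-numbers $0,p,2p,\dots$. The hook length at a box $(i,j)$ of the rectangle is $1 + p(a-i) + p(b-j)$. Thus all hook lengths of $\lambda$ are prime to $p$. It follows that the Young symmetrizer of $\lambda$ is a unit multiple of an idempotent $e \in \ZZ_{(p)}[\Sigma_m]$, and that \eqref{eq:kac} is a unit.

Let $\epsilon \in \ZZ_{(p)}[\Sigma_{m+1}]$ be the product of $e$ with the projection onto those eigenspaces of $\Omega$ whose eigenvalue is congruent to $b-a+1$ modulo $p$. This projection is a polynomial in $\Omega$ over $\ZZ_{(p)}$ and commutes with $e$, so $\epsilon$ is idempotent.

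\begin{proposition}
\label{prop:young}
Let $Z = eW^{\otimes m}$ and $P = \epsilon W^{\otimes (m+1)} \subset W \otimes Z$.
\begin{enumerate}
\item The module $Z$ is nonzero. If $W'$ has rank $(a'|b')$ with $a' < a$ and $b' < b$, then $e(W')^{\otimes m} = 0$.
\item The projection $P \to W_0 \otimes Z$ is an isomorphism. Its inverse is the sum of the inclusion $W_0 \otimes Z \subset W \otimes Z$ and a map $W_0 \otimes Z \to W_1 \otimes Z$ which lowers the level in $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
All these modules are free, and so the first statement follows from the criterion in characteristic zero.

Let $V$ be the lowest level of $Z$. The map $\Lambda\nn \otimes V \to Z$ is rationally surjective. If it had a kernel modulo $p$, this kernel would meet the socle $\Lambda^{ab}\nn \otimes V/p$, which is impossible because \eqref{eq:kac} is a unit. Hence $\Lambda \nn \otimes V \to Z$ is an isomorphism.

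A box added to $\lambda$ in a row $i \leq a$ has content $b-a+1+p(a-i)$. A box added in a column $j \leq b$ has content $b-a-1-p(b-j)$. No other box gives a nonzero summand. As $p$ is odd, $P_\QQ$ is exactly the sum of the summands of the first kind. These have the same lowest level as $Z$, while those of the second kind begin one level higher. Therefore $P$ contains $W_0 \otimes V$, and is rationally generated by it over $\Lambda \nn$. In the composite
\[
\Lambda\nn \otimes W_0 \otimes V \to P \to (W/W_1) \otimes Z
\]
both maps are $\nn$-equivariant, and $\nn$ acts trivially on $W/W_1$. So the composite is an isomorphism. As the first map is rationally surjective, both maps are isomorphisms. The last assertion holds because they preserve the total level.
\end{proof}

Both statements persist after extension of scalars to a graded field $K_*$ of characteristic $p$ which is concentrated in even degrees. They therefore apply to any finite-dimensional graded $K_*$-module, split into its even and odd degree parts.

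\subsection{Comodules}

Let $\Gamma$ be a graded-commutative Hopf algebra over such a field $K_*$. We use two standard results \cite{sweedler}. First, if $B$ is a $\Gamma$-module in the category of $\Gamma$-comodules, with primitives $B^\Gamma$, then the action map $B^\Gamma \otimes \Gamma \to B$ is an isomorphism; this is the fundamental theorem of Hopf modules. Second, a finite-dimensional Hopf algebra is projective as a comodule over itself, and its projective comodules form a tensor ideal. We call $\Gamma$ {\em unipotent} if each nonzero comodule has a nonzero primitive.

\begin{lemma}
\label{lem:extend}
Suppose that $\Gamma$ is unipotent, and that $\Gamma_1 \subset \Gamma_2 \subset \Gamma_3$ are finite-dimensional Hopf subalgebras. Let $V$ be a $\Gamma_1$-module in $\Gamma$-comodules, and let $W$ be a projective $\Gamma_3$-comodule. Then there is a nonzero finite-dimensional trivial comodule $U$ such that the action of $\Gamma_1$ on $V \otimes U \otimes W$ extends to an action of $\Gamma_2$ in $\Gamma$-comodules.
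\end{lemma}

\begin{proof}
Work in the category of $\Gamma_1$-modules in $\Gamma_3$-comodules. A nonzero primitive in any object generates a free module, by the fundamental theorem. Hence $\Gamma_2$ has a filtration whose quotients are shifts of $\Gamma_1$. Since $\Gamma_1 \otimes W$ is projective in this category, the filtration splits after tensoring with $W$, giving $\Gamma_2 \otimes W \cong \Gamma_1 \otimes U \otimes W$. Now apply $V \otimes_{\Gamma_1}(-)$.
\end{proof}

\section{Presentable linear $\infty$-categories}

We write $\Cat_R$ for the symmetric monoidal $\infty$-category of modules over $\Mod_R$ in presentable $\infty$-categories. If $\C$ is such a module and $A$ is an associative $R$-algebra, then $\Mod_A(\C)$ denotes the $\infty$-category of left $A$-modules in $\C$. This section reduces the main theorem to the existence of a single nonzero compact object.

\subsection{Compact morphisms}

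\begin{definition}
A map $X \to X'$ in a stable presentable $\infty$-category is {\em compact} if the transformation $\hom(X',-) \to \hom(X,-)$ factors through a colimit-preserving functor to spectra.
\end{definition}

If $f\co X \to X'$ is compact, the composite of $f$ with any map from $X'$ to a filtered colimit factors through a stage of the colimit. Compact maps form an ideal, and they are preserved by any functor with a colimit-preserving right adjoint. For dualizable $\infty$-categories our definition agrees with the usual one, and we have the following facts \cite[D.7]{lurie-sag}, \cite[\S1]{efimov}.
\begin{itemize}
\item An invertible object $\C$ of $\Cat_R$ is a dualizable stable $\infty$-category. If $\C$ is dualizable then so is $\Mod_A(\C)$.
\item In a dualizable $\infty$-category, every object $X$ is the colimit of a filtered system whose maps $X_\alpha \to X$ are compact. Every compact map is a composite of two compact maps.
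\item If $\C$ and $\D$ are dualizable, the external product of compact maps in $\C$ and $\D$ is compact in $\C \otimes \D$.
\end{itemize}

For a filtered system $\{W_\alpha\}$, consider the exact functor
\[
\Phi(X) = \cofib\bigl(\colim \hom(X,W_\alpha) \to \hom(X,\colim W_\alpha)\bigr).
\]
An object is compact precisely when all such functors vanish on it, and they all carry compact maps to zero. We obtain the following form of the Fredholm alternative.

\begin{lemma}
\label{lem:fredholm}
Suppose that $g,e\co X \to X'$ are maps such that every $\Phi(g)$ is an equivalence and every $\Phi(e)$ is zero. Then $\cofib(g-e)$ is compact. In particular, $\cofib(1-e)$ is compact for any compact endomorphism $e$.
\end{lemma}

The next two statements are versions of results of Efimov \cite{efimov}. We include the proofs.

\begin{proposition}
\label{prop:colimit}
Let $\C$ be a dualizable $R$-linear $\infty$-category, and $A = \colim A_\alpha$ a filtered colimit of $R$-algebras. If $P$ is compact in $\Mod_A(\C)$, then $P \oplus \Sigma P$ is extended from a compact object of some $\Mod_{A_\alpha}(\C)$.
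\end{proposition}

\begin{proof}
We have $P = \colim A \otimes_{A_\alpha} P$, so $P$ is a retract of some $A \otimes_{A_\alpha} P$. Approximating $P$ by compact maps, we find compact maps $X \to X' \to P$ of $A_\alpha$-modules such that $A \otimes_{A_\alpha} X \to P$ has a section. The composite $X' \to P \to A \otimes_{A_\alpha} X$ factors through some $A_\beta \otimes_{A_\alpha} X$. Precomposing with $X \to X'$ gives a compact endomorphism $e$ of $A_\beta \otimes_{A_\alpha} X$, whose extension to $A$ is an idempotent with image $P$. The object $\cofib(1-e)$ is as required.
\end{proof}

\begin{proposition}
\label{prop:lift}
Let $\C$ be dualizable, and let $\C_0 \subset \C$ be the localizing subcategory generated by the compact objects. Then $\C/\C_0$ has no nonzero compact object.
\end{proposition}

\begin{proof}
Let $L\co \C \to \C$ be the localization away from $\C_0$; it preserves colimits. Suppose that $P$ is a local object which is compact in $\C/\C_0$. Choose compact maps $X \to X' \to P$ such that $LX \to P$ has a section. The composite $X' \to P \to LX \to LX/X$ has target in $\C_0$, so it factors through a compact object $Q$. Let $\tilde X$ and $\tilde X'$ be the fibers of $X \to Q$ and $X' \to Q$. The map $\tilde X' \to LX$ lifts to $X$, and we let $e$ be the composite $\tilde X \to \tilde X' \to X$.

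Let $g\co \tilde X \to X$ be the canonical map. Since $\Phi(Q) = 0$, the map $\Phi(g)$ is an equivalence and $\Phi(e) = 0$. So $\cofib(g-e)$ is compact and lies in $\C_0$. But $L\cofib(g-e) \simeq P \oplus \Sigma P$, and therefore $P=0$.
\end{proof}

\subsection{Invertible $\infty$-categories}

Let $\C \in \Cat_R$ be invertible. Since $\ZZ$ is the free $\EE_1$-group on one generator, the tensor powers $\C^{\otimes i}$ form a $\ZZ$-graded $R$-linear monoidal $\infty$-category with $\Mod_R$ in degree zero. For $X \in \C$ and $Y \in \C^{-1}$ we can thus form the $R$-modules $X \otimes Y$ and $Y \otimes X$, the object $X \otimes Y \otimes X$ of $\C$, and so on. In such expressions $R$-modules are central.

The modules $X \otimes Y$ generate $\Mod_R$ under colimits. The functor from $\C \otimes \C^{-1}$ to $\C \otimes_R \C^{-1} \simeq \Mod_R$ has a colimit-preserving right adjoint. Hence the product of a compact map in $\C$ and a compact map in $\C^{-1}$, in either order, factors through a finite cell $R$-module.

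\begin{proposition}
\label{prop:reduction}
Suppose that, for every nonzero commutative $R$-algebra $R'$, every invertible object of $\Cat_{R'}$ has a nonzero compact object. Then every invertible $\C \in \Cat_R$ is the $\infty$-category of modules over an Azumaya $R$-algebra.
\end{proposition}

\begin{proof}
The localization $L$ above is an $R$-linear colimit-preserving endofunctor of $\C$. As $\C$ is invertible, the monoidal $\infty$-category of such endofunctors is $\Mod_R$. Hence $L = R' \otimes (-)$ for an idempotent commutative $R$-algebra $R'$, and $\C/\C_0 = R' \otimes_R \C$. By Proposition~\ref{prop:lift} we have $R' = 0$. So $\C$ is compactly generated, and the same is true of $\C^{-1}$.

It follows that $R$ lies in the thick subcategory generated by $P \otimes P'$, for some compact $P \in \C$ and $P' \in \C^{-1}$. Any $X \in \C$ then lies in the thick subcategory generated by $P \otimes (P' \otimes X)$, so $P$ is a generator. Thus $\C$ is the $\infty$-category of modules over $\End(P)$, which is Azumaya by \cite[3.15]{antieau-gepner}.
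\end{proof}

\section{Residue fields}

In this section we show that compact objects descend from certain residue fields, and we give the two examples that will be needed. We fix an odd prime $p$.

\subsection{Profinite residue fields}

Let $R_0$ be a $p$-local $\EE_\infty$-ring equipped with an auxiliary $\ZZ$-grading by {\em weight}; it may be concentrated in weight zero. Until Section~\ref{sec:examples}, tensor products of modules are taken over $R_0$, and perfect modules are understood to be graded. Homotopy groups are always summed over all weights.

\begin{definition}
\label{def:profinite}
A {\em profinite residue field} of $R_0$ is a graded associative $R_0$-algebra $K$, concentrated in weight zero, with the following properties.
\begin{enumerate}
\item The product on $K$ is homotopy commutative, and $K_*$ is a graded field of characteristic $p$ concentrated in even degrees.
\item The module $K$ is a sequential colimit of perfect modules, and $K \otimes M \neq 0$ for every nonzero perfect module $M$.
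\item The two unit maps from $K_*$ to $\Gamma = \pi_*(K \otimes K)$ agree, and $\Gamma$ is a union of finite-dimensional subalgebras.
\end{enumerate}
\end{definition}

Fix such a $K$ and write $hM = \pi_*(K \otimes M)$. Then $\Gamma$ is a graded-commutative Hopf algebra and $h$ is a symmetric monoidal homology theory with values in $\Gamma$-comodules. By (2) and (3), $\Gamma$ has countable dimension and is the union of a sequence of finite-dimensional Hopf subalgebras. It is unipotent, because $\Gamma = hK$ is a filtered colimit of the homologies of finite cell modules, and these are iterated extensions of trivial comodules. By (2), tensor products of nonzero perfect modules are nonzero, and $h$ detects equivalences between perfect modules.

We call a map a {\em ghost} if $h$ takes it to zero. Let $I = \fib(R_0 \to K)$, and write $I = \colim N_j$ with $N_j$ perfect. The resulting maps $g_j\co N_j \to R_0$ are ghosts.

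\subsection{Annihilating ghosts}

\begin{definition}
Let $u\co P \to X \otimes Z$ be a map, where $P$, $X$ and $Z$ are perfect and $Z \neq 0$. We say that $u$ has {\em symbol} $\sigma\co U \to hX$ if there are an isomorphism $hP \cong U \otimes hZ$ and a finite increasing filtration $F_i$ of $hZ$, both $K_*$-linear, such that $h(u) - \sigma \otimes 1$ takes $U \otimes F_i$ into $hX \otimes F_{i-1}$ for all $i$.
\end{definition}

Symbols are compatible with composition with maps $X \to X'$. They are also compatible with tensor products, using the product filtration. In particular we may replace $Z$ by $Z \otimes Z'$ without changing the symbol. Given finitely many maps with the same $X$, we can thus arrange that they have the same filtered $Z$, and then their sum has the sum of their symbols. A map whose symbol is an isomorphism is an equivalence.

\begin{lemma}
\label{lem:parity}
For any perfect module $X$, there is a map whose symbol is the inclusion of the even part of $hX$, and a map whose symbol is the inclusion of the odd part.
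\end{lemma}

\begin{proof}
The second statement follows from the first by suspension. There is nothing to prove unless $hX$ has dimension $(a|b)$ with $a,b \geq 1$. In that case Proposition~\ref{prop:young} shows that $\epsilon X^{\otimes(m+1)} \to X \otimes eX^{\otimes m}$ is as required, using the filtration by level.
\end{proof}

\begin{proposition}
\label{prop:square}
Let $g\co N \to R_0$ be a ghost with $N$ perfect. Then $g \otimes g \otimes Z = 0$ for some nonzero perfect module $Z$.
\end{proposition}

\begin{proof}
The map $h(\fib g) \to hN$ is onto with kernel $\Sigma^{-1}K_*$, and so it is an isomorphism in even degrees. Applying Lemma~\ref{lem:parity} to $\fib g$, we obtain a map $u_g\co P \to N \otimes Z$ whose symbol is the inclusion of $(hN)_{\mathrm{even}}$ and which satisfies $(g \otimes Z) u_g = 0$. In the same way we obtain $u_{g \otimes g}$. Let $u'$ be a map whose symbol is the inclusion of $(hN)_{\mathrm{odd}}$.

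The three maps $u_{g \otimes g}$, $u_g \otimes u'$ and $u' \otimes u_g$ are annihilated by $g \otimes g$. Their symbols are the inclusions of
\[
(hN \otimes hN)_{\mathrm{even}}, \qquad (hN)_{\mathrm{even}} \otimes (hN)_{\mathrm{odd}}, \qquad (hN)_{\mathrm{odd}} \otimes (hN)_{\mathrm{even}},
\]
whose direct sum is $hN \otimes hN$. After enlarging $Z$, the sum of the three maps is therefore an equivalence onto $N \otimes N \otimes Z$.
\end{proof}

So far we have not used the finiteness of $\Gamma$. It enters through Smith's argument.

\begin{lemma}
\label{lem:smith}
Let $\Gamma' \subset \Gamma$ be a finite-dimensional Hopf subalgebra. There are a finite-dimensional Hopf subalgebra $\Gamma'' \supset \Gamma'$ and a nonzero perfect module $Z$ such that $hZ$ is a projective $\Gamma''$-comodule.
\end{lemma}

\begin{proof}
Choose a perfect module $Y$ with a map to $K$ such that the image of $hY \to \Gamma$ contains $\Gamma'$. Let $\Gamma''$ be the subalgebra generated by the matrix coefficients of $hY$. It is a finite-dimensional sub-bialgebra, hence a Hopf subalgebra, and it contains $\Gamma'$. As a comodule, $\Gamma''$ is a quotient of a finite sum of shifts of tensor powers of $hY$, and so it is a summand of one.

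Thus there is a perfect module $X$ such that $hX = F \oplus F'$ is a $\Gamma''$-comodule, with $F$ nonzero and projective. Replacing $X$ by $X \oplus \Sigma X$, we may assume that $F$ is nonzero in both parities. Let $e$ be the idempotent attached to the dimension of $hX$, and let $Z = eX^{\otimes m}$. We have a $\Sigma_m$-equivariant splitting of $(hX)^{\otimes m}$ into $(F')^{\otimes m}$ and a projective comodule. By Proposition~\ref{prop:young}, $e$ annihilates the first summand but not the whole.
\end{proof}

\begin{proposition}
\label{prop:kill}
Let $g\co N \to R_0$ be a ghost with $N$ perfect. Then there is a nonzero perfect module $Z$ such that $g \otimes Z$ is null as a map of underlying modules.
\end{proposition}

\begin{proof}
The extension $K_* \to h(\cofib g) \to \Sigma hN$ is defined over some finite-dimensional Hopf subalgebra. It therefore splits after tensoring with $hZ$, for $Z$ as in Lemma~\ref{lem:smith}. So $g \otimes Z$ has filtration at least two in the $K$-based Adams spectral sequence: it factors through $I \otimes I \otimes Z \to Z$. By compactness it factors through $g_j \otimes g_j \otimes Z$ for some $j$. Now apply Proposition~\ref{prop:square}.
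\end{proof}

\subsection{Approximation by matrix algebras}

We now forget the weights.

\begin{theorem}
\label{thm:matrix}
Let $K$ be a profinite residue field of $R_0$. There are perfect modules $Z_1,Z_2,\dots$ with $hZ_j \neq 0$ and a map of associative $R_0$-algebras
\[
K \longrightarrow \colim_j \End(Z_1 \otimes \dots \otimes Z_j).
\]
\end{theorem}

\begin{proof}
Write $\Gamma$ as the union of finite-dimensional Hopf subalgebras $K_* = \Gamma_0 \subset \Gamma_1 \subset \cdots$. We choose the $Z_j$ inductively so that
\begin{itemize}
\item the map $g_j \otimes Z_j$ is null, and
\item the comodule $V_j = h(Z_1 \otimes \dots \otimes Z_j)$ has an action of $\Gamma_j$ which extends the action of $\Gamma_{j-1}$ on $V_{j-1}$.
\end{itemize}
The second condition is achieved by Lemmas~\ref{lem:extend} and~\ref{lem:smith}, since a finite-dimensional trivial comodule is the homology of a sum of shifts of $R_0$. We then achieve the first by tensoring with a module from Proposition~\ref{prop:kill}.

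Let $A$ be the colimit of the algebras $\End(Z_1 \otimes \dots \otimes Z_j)$, and let $B = hA = \colim \End(V_j)$. By the second condition there is a map of comodule algebras $\Gamma \to B$. Hence $B \cong B^\Gamma \otimes \Gamma$, and the left $B$-module $B \otimes_\Gamma K_*$ is free of rank one over $B^\Gamma$.

By the first condition, $I \otimes A \otimes W \to A \otimes W$ is zero on homotopy groups for every module $W$. Taking $W = R_0$ and $W = \Sigma I$, we find that the sequence
\[
0 \to \pi_* A \to hA \to h(\Sigma I \otimes A)
\]
is exact. The kernel of the last map consists of the primitives, so $\pi_* A = B^\Gamma$.

The ring $B$ is the union of a sequence of graded matrix algebras over $K_*$. It is therefore von Neumann regular, and all of its graded left ideals are countably generated, hence projective. So $B \otimes_\Gamma K_*$ has projective dimension at most one over $B = \pi_*(K \otimes A)$, and is realized by a $(K \otimes A)$-module $M$. As an $A$-module, $M$ is free of rank one. The action of $K$ is then an algebra map $K \to \End_A(M) \simeq A^\op$. Replacing each $Z_j$ by its dual completes the proof.
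\end{proof}

\begin{corollary}
\label{cor:descend}
Let $K$ be a profinite residue field of $R_0$, and $\C$ a dualizable $R_0$-linear $\infty$-category. If $\Mod_K(\C)$ has a nonzero compact object, then $\C$ has a compact object $P$ with $K \otimes P \neq 0$.
\end{corollary}

\begin{proof}
Let $K \to A = \colim A_j$ be the map of Theorem~\ref{thm:matrix}, and let $Q$ be a nonzero compact object of $\Mod_K(\C)$. By the fundamental theorem of Hopf modules, $hA$ is a nonzero free module over $hK = \Gamma$. Hence
\[
K \otimes (A \otimes_K Q) \simeq (K \otimes A) \otimes_{K \otimes K} (K \otimes Q)
\]
is a nonempty sum of shifts of $K \otimes Q$. This is nonzero, as $Q$ is a retract of $K \otimes Q$.

The object $A \otimes_K Q$ is compact in $\Mod_A(\C)$. By Proposition~\ref{prop:colimit}, its sum with its suspension is extended from a compact object $P$ of some $\Mod_{A_j}(\C)$. Then $K \otimes P \neq 0$. Since $A_j$ is perfect, the forgetful functor to $\C$ has a colimit-preserving right adjoint, and so $P$ is compact in $\C$.
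\end{proof}

\subsection{Morava $K$-theory}
\label{sec:examples}

Fix $n \geq 1$. Let $E$ be the completed Johnson--Wilson spectrum, with
\[
E_* = \ZZ_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm 1}]^\wedge_{I_n}.
\]
It is an $\EE_\infty$-ring, being the homotopy fixed points of a finite group of order dividing $n(p^n-1)$ acting on a Lubin--Tate spectrum \cite{goerss-hopkins}. Let $K = E/I_n$ be Morava $K$-theory. As $p$ is odd, $K$ has a homotopy commutative and associative product over $E$ \cite{strickland}, and this extends to the structure of an associative $E$-algebra \cite{angeltveit}. We fix such a structure.

\begin{proposition}
\label{prop:sphere}
The algebra $K$ is a profinite residue field of $L_n^f\Sph$.
\end{proposition}

\begin{proof}
The spectrum $K$ has countably many cells. A finite $p$-local spectrum with no $K$-homology has type greater than $n$, so its $L_n^f$-localization is zero. For any perfect $L_n^f\Sph$-module $M$, the sum $M \oplus \Sigma M$ is the localization of a finite spectrum; this gives condition (2). Condition (3) follows from the well-known formula
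\[
K_*K = K_*[t_1,t_2,\dots]/(v_nt_i^{p^n} - v_n^{p^i}t_i) \otimes \Lambda(\tau_0,\dots,\tau_{n-1}),
\]
together with the invariance of $v_n$ modulo $I_n$.
\end{proof}

The second example depends on the chromatic Nullstellensatz. We write $E_n(k)$ for the Lubin--Tate spectrum of a perfect $\FF_p$-algebra $k$.

\begin{theorem}[{\cite[Theorem 5.1, Theorem D]{bsy}}]
\label{thm:bsy}
For any $T(n)$-local $\EE_\infty$-ring $R$, there are a perfect $\FF_p$-algebra $k$ and an $\EE_\infty$-map $R \to E_n(k)$ which detects nilpotence: if a map between compact $T(n)$-local $R$-modules becomes null over $E_n(k)$, then some tensor power of it is null. Any nonzero rational $\EE_\infty$-ring maps to $L[u^{\pm 1}]$ for some field $L$, where $|u| = 2$.
\end{theorem}

For any ring map $E \to E_n(k)$, the sequence $(p,v_1,\dots,v_{n-1})$ is regular on $\pi_* E_n(k)$ and generates the Landweber ideal. Hence $\pi_*(K \otimes_E E_n(k)) = k[u^{\pm 1}]$. Note also that if $R$ is a commutative $E$-algebra, then perfect $(K \otimes_E R)$-modules are compact $T(n)$-local modules over $L_{T(n)}R$.

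\begin{corollary}
\label{cor:point}
Let $R$ be a commutative $E$-algebra, and suppose that $y \in \pi_{2i}(K \otimes_E R)$ is not a unit. There is an $\EE_\infty$-map $R \to S$ such that $\pi_*(K \otimes_E S)$ is a graded field concentrated in even degrees, in which $y$ is zero.
\end{corollary}

\begin{proof}
The cofiber of $y$ is nonzero and dualizable, so no tensor power of its identity map is null. By Theorem~\ref{thm:bsy}, $y$ remains a nonunit in some $k[u^{\pm 1}]$. It thus vanishes over some residue field $L$ of $k$, and we take $S = E_n(L)$.
\end{proof}

Let $K^\vee$ be the $E$-linear dual of $K$. For $i \in \ZZ$, let $R_0 = \Sym_E(\Sigma^{2i}K^\vee)$ be the free commutative $E$-algebra on $\Sigma^{2i}K^\vee$, placed in weight one. Maps of commutative $E$-algebras $R_0 \to R$ are classified by $\pi_{2i}(K \otimes_E R)$. We regard $E$ and $K$ as $R_0$-algebras through the augmentation.

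\begin{proposition}
\label{prop:free}
The algebra $K$ is a profinite residue field of $\Sym_E(\Sigma^{2i}K^\vee)$.
\end{proposition}

\begin{proof}
The bar resolution builds $K$ from countably many $R_0$-cells. If $M$ is a nonzero perfect graded module, its part of lowest weight survives to $E \otimes_{R_0} M$. This is a perfect module over the graded local ring $E$, and so $K \otimes_{R_0} M \neq 0$ by Nakayama's lemma. This proves (2).

We have
\[
K \otimes_{R_0} K \simeq K \otimes_E K \otimes_E H, \qquad H = \Sym_E(\Sigma^{2i+1}K^\vee).
\]
The two units agree because $E_* \to K_*$ is onto, and the weight zero part of $\Gamma$ is finite-dimensional. It remains to prove that any homogeneous element $\gamma \in \Gamma$ of positive weight is nilpotent.

Choose $H \to L_{T(n)}H \to E_n(k)$ as in Theorem~\ref{thm:bsy}. As a map of $E$-algebras, this is classified by an element of $\pi_{2i+1}(K \otimes_E E_n(k))$, and that group is zero. So the map factors through the augmentation of $H$, and multiplication by $\gamma$ on $K \otimes_E K \otimes_E H$ becomes null over $E_n(k)$. Some tensor power of this multiplication map is therefore null. Composing with the unit and the product, we find that $\gamma$ is nilpotent.
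\end{proof}

\section{Compact generators}
\label{sec:generators}

In this section $(E,K)$ denotes either the pair of Section~\ref{sec:examples} or the pair $(\QQ,\QQ)$. We first construct compact objects over a special class of rings, and then reduce the general case to this one.

\subsection{Rings whose even coefficients form a field}
\label{sec:hereditary}

Let $R$ be a commutative $E$-algebra and put $A = K \otimes_E R$. Throughout this subsection and the next we assume that {\em the even part of $\pi_* A$ is a graded field}.

By Theorem~\ref{thm:bsy} and Corollary~\ref{cor:point}, we may choose an $\EE_\infty$-map $R \to S$ such that the homotopy of $F = K \otimes_E S = A \otimes_R S$ is a graded field concentrated in even degrees. Tensor products are now taken over $R$. For an $A$-module $M$ and an $R$-module $W$ we write
\[
\omega M = \pi_*(F \otimes_A M), \qquad hW = \omega(A \otimes W).
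\]
The functor $h$ has a K\"unneth isomorphism. A map of $A$-modules is a {\em ghost} if $\omega$ takes it to zero, or equivalently if it becomes null over $F$. Thus ghosts remain ghosts after tensoring with any $R$-module.

\begin{definition}
An $A$-module $N$ is {\em even} if it is a finite iterated extension of even suspensions of $A$. Its {\em length} is the number of these, which is the dimension of $\omega N$.
\end{definition}

\begin{lemma}
\label{lem:even}
\begin{enumerate}
\item If $N$ is even, then any nonzero map $\Sigma^{2i}A \to N$ has even cofiber.
\item Any map $N \to N'$ of even modules factors through an even module $N''$, in such a way that $\fib(N \to N'')$ and $\cofib(N'' \to N')$ are even.
\item Any finite cell $A$-module is of the form $N \oplus \Sigma N'$ with $N$ and $N'$ even.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $N$ as an extension $N_1 \to N \to \Sigma^{2j}A$. The composite $\Sigma^{2i}A \to \Sigma^{2j}A$ is an equivalence or zero. In the first case the cofiber is $N_1$. In the second case the map lifts to $N_1$, and we use induction on the length.

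For (2), let $T \to N$ be the bottom cell, and again use induction on the length. If $T \to N'$ is zero, factor the induced map $N/T \to N'$. Otherwise $N'/T$ is even by (1); factor $N/T \to N'/T$ and pull the factorization back along $N' \to N'/T$.

For (3), we show by induction that a module with $r$ cells has such a splitting with total length at most $r$. After suspending if necessary, it is the cofiber of a map $(s,t)\co \Sigma^{2i}A \to N \oplus \Sigma N'$ whose target has total length less than $r$. If $s = 0$, it is $N \oplus \cofib(t)$, and $\cofib(t)$ is the suspension of an even module. If $s \neq 0$, it is an extension of the even module $\cofib(s)$ by $\Sigma N'$, and so it has a cell structure with fewer than $r$ cells.
\end{proof}

By (2), a ghost between even modules is zero. It follows, again by (2), that the even modules form an abelian subcategory of the homotopy category. Its short exact sequences are the cofiber sequences, its objects have finite length, and $\omega$ is exact and faithful on it. By (3), the homotopy category of finite cell modules modulo ghosts is the product of two copies of this abelian category. Let $\HH$ be the $\Ind$-completion of this product.

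Passing to filtered colimits gives a functor $M \mapsto [M]$ from $A$-modules to $\HH$. For a finite cell module $N$, the group $\Hom_\HH([N],[M])$ is the group of maps $N \to M$ modulo ghosts. The functor $\omega$ extends to an exact faithful functor on $\HH$, and an object of $\HH$ has finite length when its image under $\omega$ is finite-dimensional.

\begin{lemma}
\label{lem:injective}
If $J$ is an $S$-module, then every quotient of $[A \otimes J]$ in $\HH$ is injective.
\end{lemma}

\begin{proof}
The map $A \otimes J \to F \otimes J$ is a split monomorphism of $A$-modules, so every ghost with target $A \otimes J$ is zero. If $N' \to N \to N''$ is a short exact sequence of even modules, then $\Sigma^{-1}N'' \to N'$ is a ghost. Hence every map $N' \to A \otimes J$ extends over $N$. The same holds for the suspended sequence, and so $[A \otimes J]$ is injective by Baer's criterion.

For an even module $M$, any map $M \to \Sigma N''$ lifts to $\Sigma N$, because the obstruction $M \to \Sigma^2N'$ is a ghost between even modules. Thus $\Ext^1([M],-)$ is right exact on objects of finite length, and by passage to filtered colimits on all of $\HH$. It follows that quotients of injective objects are injective.
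\end{proof}

\begin{proposition}
\label{prop:summand}
Let $q\co W \to W'$ be a map of $R$-modules such that $h(q)$ has finite rank. Suppose that its kernel is the image of $hJ$, for some $S$-module $J$ and some $R$-module map $J \to W$. Then there are a finite cell $A$-module $N$ and a map $s\co N \to A \otimes W$ with the following property. For any map $t\co M \to A \otimes W$ from a finite cell $A$-module, there is a map $r\co M \to N$ such that $\omega(qsr) = \omega(qt)$.
\end{proposition}

\begin{proof}
The kernel of $[A \otimes W] \to [A \otimes W']$ is the image of $[A \otimes J]$, so it is injective. Any complement to it has finite length and is of the form $[N]$. Let $s$ represent the inclusion of $[N]$, and let $r$ represent the composite of $[t]$ with the projection onto $[N]$.
\end{proof}

\subsection{A compact endomorphism}

\begin{theorem}
\label{thm:special}
Let $R$ and $A$ be as in Section~\ref{sec:hereditary}, and let $\C \in \Cat_R$ be invertible. Then $\Mod_A(\C)$ has a nonzero compact object.
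\end{theorem}

\begin{proof}
We first produce objects whose product satisfies the hypothesis of Proposition~\ref{prop:summand}. Products of objects of $\C$ and $\C^{-1}$ generate $\Mod_R$, so $h$ is nonzero on one of them. Approximating by compact maps, we find compact maps $X_0 \to X'$ in $\C$ and $Y_0 \to Y'$ in $\C^{-1}$ whose product is nonzero under $h$. Define
\[
X^0 = S \otimes X', \qquad X^1 = S \otimes \cofib(X_0 \to X^0), \qquad X = \fib(X^0 \to X^1).
\]
Let $f\co X_0 \to X^0$ and $u\co X \to X^0$ be the canonical maps. Define $Y^0$, $Y^1$, $Y$, $f'\co Y_0 \to Y^0$ and $v\co Y \to Y^0$ in the same way.

The map $hW \to h(S \otimes W)$ is injective for every $R$-module $W$. Hence $h(f \otimes f')$ is nonzero, and it has finite rank because $f$ and $f'$ are compact. For the same reason, $h(u \otimes D)$ and $h(f \otimes D)$ have the same image for any $D \in \C^{-1}$, and similarly for $v$ and $f'$.

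Choose $C \in \C$ and $D \in \C^{-1}$ with $h(D \otimes C) \neq 0$. Since $R$-modules are central, the K\"unneth formula gives an isomorphism
\[
h(X \otimes Y) \otimes h(D \otimes C) \cong h(X \otimes D) \otimes h(C \otimes Y),
\]
natural in $X \in \C$ and $Y \in \C^{-1}$. This identifies $h(u \otimes v) \otimes 1$ with the tensor product of the linear maps $h(u \otimes D)$ and $h(C \otimes v)$. We conclude that
\[
\im h(u \otimes v) = \im h(f \otimes f'), \qquad \ker h(u \otimes v) = \ker h(u \otimes Y) + \ker h(X \otimes v).
\]
So $h(u \otimes v)$ has finite nonzero rank, and its kernel is the image of the homology of the $S$-module $\Sigma^{-1}(X^1 \otimes Y) \oplus \Sigma^{-1}(X \otimes Y^1)$. Proposition~\ref{prop:summand} thus applies to $u \otimes v$, and by the same argument to $v \otimes u$. We obtain maps $s\co N \to A \otimes X \otimes Y$ and $s'\co N' \to A \otimes Y \otimes X$.

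Next we construct the endomorphism. Choose compact maps $X_1 \to X$ and $Y_1 \to Y$ such that $s$ and $s'$ lift to $A \otimes X_1 \otimes Y_1$ and $A \otimes Y_1 \otimes X_1$. Let $u_1\co X_1 \to X^0$ and $v_1\co Y_1 \to Y^0$ be the restrictions of $u$ and $v$; we may also arrange that $h(u_1 \otimes v_1) \neq 0$. The map $X_1 \otimes Y_1 \to X \otimes Y$ factors through a finite cell $R$-module $Q$. Apply Proposition~\ref{prop:summand} to $t\co A \otimes Q \to A \otimes X \otimes Y$, and let $a$ be the composite
\[
A \otimes X_1 \otimes Y_1 \to A \otimes Q \xrightarrow{r} N \to A \otimes X_1 \otimes Y_1.
\]
Then $(u_1 \otimes v_1)(1-a)$ is a ghost. Similarly we obtain an endomorphism $b$ of $A \otimes Y_1 \otimes X_1$, factoring through the extension to $A$ of a map $Y_1 \otimes X_1 \to Q'$ to a finite cell $R$-module, such that $(v_1 \otimes u_1)(1-b)$ is a ghost. Let
\[
e = (a \otimes X_1) \circ (X_1 \otimes b).
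\]
This is an endomorphism of the object $A \otimes X_1 \otimes Y_1 \otimes X_1$ of $\Mod_A(\C)$.

We claim that $e$ is compact. It factors through the $A$-linear extension $\mu$ of the composite
\[
X_1 \otimes Q' \xrightarrow{1 \otimes \beta} A \otimes X_1 \otimes Y_1 \otimes X_1 \xrightarrow{\alpha \otimes 1} A \otimes Q \otimes X_1,
\]
where $\alpha\co X_1 \otimes Y_1 \to Q$ and $\beta\co Q' \to A \otimes Y_1 \otimes X_1$ are the maps occurring in $a$ and $b$. For $M \in \Mod_A(\C)$, precomposition with $\mu$ factors naturally as
\[
\hom_\C(Q \otimes X_1, M) \to \hom_R(Q' \otimes Q, Y_1 \otimes M) \to \hom_\C(X_1 \otimes Q', M).
\]
Here the first map tensors on the left with $Y_1$, precomposes with $\beta$, and uses the action of $A$ on $M$. The second tensors on the left with $X_1$, composes with $\alpha$, and contracts the two copies of $Q$ by duality. The middle term preserves colimits in $M$, which proves the claim.

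By Lemma~\ref{lem:fredholm}, the cofiber of $1-e$ is compact. It remains to see that it is nonzero. Let $w = u_1 \otimes v_1 \otimes u_1 \otimes v_1$, so that $h(w) = h(u_1 \otimes v_1)^{\otimes 2} \neq 0$. Ghosts are stable under tensoring with $R$-modules, and so the composites of $w$ with $1 - a \otimes X_1 \otimes Y_1$ and with $1 - X_1 \otimes b \otimes Y_1$ are both ghosts. Therefore $w \circ ((1-e) \otimes Y_1)$ is a ghost. As $w$ is not a ghost, $1-e$ cannot be an equivalence.
\end{proof}

\subsection{Killing even classes}

\begin{proposition}
\label{prop:general}
Let $R$ be a commutative $E$-algebra with $K \otimes_E R \neq 0$, and let $\C \in \Cat_R$ be invertible. Then $\Mod_{K \otimes_E R}(\C)$ has a nonzero compact object.
\end{proposition}

\begin{proof}
We construct a transfinite sequence of commutative $R$-algebras $R_\alpha$, starting with $R$ and taking colimits at limit ordinals, such that the algebras $A_\alpha = K \otimes_E R_\alpha$ are nonzero. At a successor stage we are given a nonunit $y \in \pi_{2i}A_\alpha$. It classifies a map from $R_0' = \Sym_E(\Sigma^{2i}K^\vee)$ to $R_\alpha$, and we set
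\[
R_{\alpha+1} = E \otimes_{R_0'} R_\alpha, \qquad A_{\alpha+1} = K \otimes_{R_0'} R_\alpha.
\]
The image of $y$ in $A_{\alpha+1}$ is zero. In the rational case $R_0'$ is a polynomial algebra, and $A_{\alpha+1}$ is the cofiber of $y$; it is nonzero. In positive height, the map $R_\alpha \to S$ of Corollary~\ref{cor:point} extends to $R_{\alpha+1}$, so again $A_{\alpha+1}$ is nonzero.

Run through all elements of even degree in $\pi_* A_\alpha$, killing each one whose image is still a nonunit, and repeat this process countably many times. In the colimit $A_\infty$, every homogeneous element of even degree is zero or a unit. By Theorem~\ref{thm:special}, applied to $R_\infty \otimes_R \C$, there is a nonzero compact object in $\Mod_{A_\infty}(\C)$.

We now show, by transfinite induction on $\alpha$, that a nonzero compact object of $\Mod_{A_\alpha}(\C)$ gives one in $\Mod_{K \otimes_E R}(\C)$. At limit ordinals this follows from Proposition~\ref{prop:colimit}. At a successor stage in the rational case, $A_{\alpha+1}$ is perfect over $A_\alpha$, so restriction of scalars preserves compact objects.

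At a successor stage in positive height, regard $\D = R_\alpha \otimes_R \C$ as an $R_0'$-linear $\infty$-category. Then $\Mod_{A_{\alpha+1}}(\C) = \Mod_K(\D)$. By Proposition~\ref{prop:free} and Corollary~\ref{cor:descend}, there is a compact object $P \in \D$ with $K \otimes_{R_0'} P \neq 0$. Then $K \otimes_E P$ is a nonzero compact object of $\Mod_{A_\alpha}(\C)$.
\end{proof}

\begin{definition}
An $\EE_\infty$-ring $R$ has {\em bounded height} if for each prime $p$ there is a nonzero finite $p$-local spectrum $V$ with $R \otimes V = 0$.
\end{definition}

\begin{theorem}
\label{thm:main}
Let $R$ be an $\EE_\infty$-ring of bounded height in which $2$ is invertible. Then every invertible object of $\Cat_R$ has a compact generator, and is the $\infty$-category of modules over an Azumaya $R$-algebra. Equivalently, the Brauer space $\Br(R)$ is the Picard space of $\Cat_R$.
\end{theorem}

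\begin{proof}
The hypotheses pass to commutative $R$-algebras. By Proposition~\ref{prop:reduction}, it suffices to assume that $R \neq 0$ and to find a nonzero compact object in an invertible $\C$. If $R$ is rational, this is Proposition~\ref{prop:general}.

Otherwise $R/p \neq 0$ for some prime $p$, which must be odd. Let $n \geq 1$ be the largest integer such that $R \otimes V \neq 0$ for a finite $p$-torsion spectrum $V$ of type $n$. Then $R_{(p)}$ is an algebra over $L_n^f\Sph$. A $v_n$-self map of $V$ is invertible on $R \otimes V$, so $L_{T(n)}R \neq 0$. By Theorem~\ref{thm:bsy}, it follows that $K \otimes R \neq 0$.

Proposition~\ref{prop:general}, applied to the $E$-algebra $E \otimes R$, gives a nonzero compact object in $\Mod_K(\C_{(p)})$. By Proposition~\ref{prop:sphere} and Corollary~\ref{cor:descend}, there is a compact object $P$ of $\C_{(p)}$ with $K \otimes P \neq 0$. Then $V \otimes P$ is nonzero. It is compact in $\C$, because tensoring with the dual of $V$ takes $\C$ into $\C_{(p)}$.
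\end{proof}

\begin{remark}
The prime $2$ is excluded because the two families of contents in the proof of Proposition~\ref{prop:young} differ by $2$, and because we use a homotopy commutative product on $K$. The bound on the height is needed to have profinite residue fields. For example, $H\FF_p$ is not one for the $p$-local sphere, since the dual Steenrod algebra contains polynomial generators.
\end{remark}

\section{Descent}
\label{sec:descent}

A map of $\EE_\infty$-rings $R \to S$ is {\em descendable} if $R$ lies in the thick tensor ideal of $R$-modules generated by $S$. For such a map, let $S^\bullet$ denote the cosimplicial ring with $S^k = S^{\otimes_R (k+1)}$. The functor $\Cat_R \to \Tot \Cat_{S^\bullet}$ is then an equivalence \cite[\S3]{mathew-galois}, \cite[D.3]{lurie-sag}.

\begin{theorem}
\label{thm:descent}
Let $R \to S$ be a descendable map, where $R$ has bounded height and $2$ is invertible in $R$.
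\begin{enumerate}
\item If $\C \in \Cat_R$ and $S \otimes_R \C$ is the $\infty$-category of modules over an Azumaya $S$-algebra, then $\C$ is the $\infty$-category of modules over an Azumaya $R$-algebra.
\item The map $\Br(R) \to \Tot \Br(S^\bullet)$ is an equivalence.
\item The group of Morita equivalence classes of Azumaya $R$-algebras which are split by $S$ is $\pi_0 \Tot B\Pic(S^\bullet)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The formation of Picard spaces commutes with limits of symmetric monoidal $\infty$-categories. So invertibility descends along $R \to S$, and we have $\Pic(\Cat_R) \simeq \Tot \Pic(\Cat_{S^\bullet})$. Theorem~\ref{thm:main} applies to $R$ and to every $S^k$, which gives the first two statements. The third follows because $B\Pic(S^k)$ is the unit component of $\Br(S^k)$.
\end{proof}

Thus every class which survives in the $(-1)$-stem of the Picard descent spectral sequence of \cite{mathew-stojanoska} is represented by an Azumaya algebra.

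\begin{example}
The map $L_n\Sph \to E_n$ is descendable by the theorem of Hopkins and Ravenel \cite[Chapter 8]{ravenel}, and hence so is $R \to E_n \otimes R$ for any $E(n)$-local $\EE_\infty$-ring $R$. At odd primes we therefore have
\[
\Br(R) \simeq \Tot \Br(E_n^{\otimes(\bullet+1)} \otimes R).
\]
In particular this applies to the $E(n)$-local sphere itself.
\end{example}

\begin{example}
Let $R$ be as in Theorem~\ref{thm:main} and let $T$ be a torus of dimension $d$. Modules over the cochain algebra $R^T$ form the localizing subcategory of $R$-modules with $\ZZ^d$-action which is generated by the trivial module. The algebra $R$, given by evaluation at a point, corresponds to the ind-unipotent part of $\Map(\ZZ^d,R)$. Its homotopy groups are the polynomial functions from $\ZZ^d$ to $\pi_* R$. The Koszul complex of the difference operators builds the trivial module from finitely many copies of this one, and so $R^T \to R$ is descendable.

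Let $S^\bullet$ be the associated cosimplicial ring. On homotopy groups, the map $S^\bullet \to \Map((\ZZ^d)^\bullet,R)$ is the inclusion of polynomial cochains into all cochains of $\ZZ^d$, which is a quasi-isomorphism. For any $\EE_\infty$-ring and $t \geq 3$, the group $\pi_t \Br$ is $\pi_{t-2}$ of the ring. Hence we obtain maps
\[
\Map(T,\tau_{\geq 3}\Br(R)) \simeq \Tot \tau_{\geq 3}\Br(S^\bullet) \to \Br(R^T) \to \Map(T,\Br(R)),
\]
where the middle arrow comes from Theorem~\ref{thm:descent}. As $T$ is stably a wedge of spheres, the composite is injective on $\pi_0$, and we get an embedding
\[
\bigoplus_{j \geq 1} H^{j+2}(T;\pi_j R) \hookrightarrow \pi_0\Br(R^T).
\]
For instance, when $R = KU[1/2]$ and $d = 4$, this produces a subgroup $\ZZ[1/2]$ of Morita equivalence classes of Azumaya algebras over $R^T$.
\end{example}

\end{document}
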